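# Negatively curved minimal surfaces equidistribute in every closed Riemannian manifold of dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension at least four contains closed immersed minimal surfaces with everywhere negative Gaussian curvature. This answers a question of A. Song. The curvature can be made arbitrarily negative, and the tangent planes equidistribute in the Grassmann bundle. In particular, every such manifold contains infinitely many closed minimal surfaces, and their union is dense. No assumption is made on the metric.

## 1. Introduction

### Previous results

Yau's Problem 101 asks whether a round sphere contains a closed minimal surface of negative curvature. Lawson [La] showed that $\mathbb S^3$ does not. Ancona, Labourie, Roig-Sanchis and Toulisse [ALRT], building on Song [S2], found examples in spheres of large dimension. Caniato [Ca] found embedded examples in $\mathbb S^4$. Mohsen [Mo] found examples in projective Kähler manifolds of complex dimension at least three.

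Song asked whether *every* closed Riemannian manifold of dimension at least four contains a closed immersed minimal surface of negative curvature. The question is listed as open in [Ca, §1.3], even for metrics near the round metric on $\mathbb S^4$.

Even without the curvature condition, little is known about minimal surfaces of higher codimension in general manifolds. Sacks and Uhlenbeck [SU] produce one branched minimal sphere when the universal cover is not contractible. Cheng and Zhou [CZ] produce one branched minimal surface in every closed manifold of dimension four or five. To my knowledge, for a general metric neither one unbranched closed minimal surface nor infinitely many branched ones were known to exist.

For hypersurfaces, Song [S1] proved that there are infinitely many. Density and equidistribution in $M$ are known for generic metrics [IMN, MNS]. Equidistribution of tangent planes, asked about in [MNS], is known for hypersurfaces that are stationary for integrands converging to area [DH].

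### Results

**Theorem 1.** *Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge4$. For every sufficiently small $\varepsilon>0$ there are a closed connected orientable surface $S_\varepsilon$ and a smooth minimal immersion $S_\varepsilon\to M$, without branch points, such that:*

1. *the Gaussian curvature of $S_\varepsilon$ is at most $-1/\varepsilon$ everywhere;*
2. *$\operatorname{Area}(S_\varepsilon)\le\varepsilon^{-C(n)}$;*
3. *for every continuous function $\phi$ on the bundle $\mathrm{Gr}$ of tangent two-planes, with its Liouville probability measure,*
$$\lim_{\varepsilon\to0}\frac1{\operatorname{Area}(S_\varepsilon)}\int_{S_\varepsilon}\phi(T_pS_\varepsilon)\,dA=\int_{\mathrm{Gr}}\phi .$$

**Corollary 2.** *Every such $(M,g)$ contains infinitely many geometrically distinct closed immersed minimal surfaces, whose tangent planes are dense in $\mathrm{Gr}$. If $n\ge5$, then for a generic metric in any conformal class there are closed embedded minimal surfaces satisfying 1–3.*

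The first statement is immediate. The second follows from White [W]: every closed minimal immersion covers a simple one, and for generic metrics every simple minimal immersion of dimension less than $n/2$ is an embedding.

By Lawson's theorem, the bound $n\geq4$ in Theorem 1 is sharp. We do not claim embeddedness for all metrics.

### Method

We place a small piece of a periodic minimal surface at every frame of $M$, correct this family to high order, and close it up by a matching argument. The result is a closed surface with very small mean curvature, whose Jacobi operator we cannot control.

We then attach, at random, many tiny minimal surfaces with four planar ends. Each acts as a weak spring between four sheets. Together the springs penalize every deformation except those induced by vector fields on $M$. On such fields the second variation is an elliptic form on $M$. This gives an $L^2$ bound for the inverse of the linearized operator. Expansion of the random network upgrades it to a pointwise bound, and a contraction argument gives an exact solution.

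The matching step follows Lax [Lx] and is in the spirit of Kahn–Markovic [KM]. The springs are analogous to the "strange term" of Cioranescu–Murat [CM]. The four-ended surface is a relative of Bryant's surfaces [B], and we study its Jacobi fields as in Montiel–Ros [MR]. Period maps were applied to periodic minimal surfaces by Arezzo–Pirola [AP]. The last step is a gluing construction in the tradition of Kapouleas [K].

### Conventions

Passing to a double cover, we assume that $M$ is oriented. Planes are oriented. Let $Z$ be the bundle of oriented orthonormal frames, with its Liouville probability measure. Let $\mathbb E$ be the group of orientation-preserving isometries of $\mathbb R^n$. Put $\mathbb R^4=\langle e_1,\dots,e_4\rangle$, $\pi_0=\langle e_1,e_2\rangle$ and $G_0=SO(2)\times SO(n-2)$.

For an immersed surface, $A$ is the second fundamental form and $H=\operatorname{tr}A$. The Jacobi operator $J$ is the linearization of $H$ on normal fields, and $X^\perp$ is the normal part of a vector $X$. A dot denotes the complex-bilinear product. For $\mathbf a\in\mathbb C^n\setminus0$ put
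$$\theta(\mathbf a)=|\mathbf a\cdot\mathbf a|^2/|\mathbf a|^4 .$$
This is invariant under complex scaling and real rotations.

## 2. Two Euclidean models

### 2.1 The periodic surface

Let $S$ be a closed surface of genus four. Four disjoint curves $a_i$ cut it into a connected planar surface $P$ with boundary curves $a_i^\pm$. We regard $P$ as a fundamental domain in the associated $\mathbb Z^4$-cover, in which the deck transformation $t_i$ takes $a_i^-$ to $a_i^+$.

**Proposition 2.1.** *There is a minimal immersion $F$ of this cover into $\mathbb R^4\subset\mathbb R^n$, with $F\circ t_i=F+\ell_i$, such that:*

1. *$A$ vanishes nowhere.*
2. *The only Jacobi fields on $S$ are $b^\perp$, $b\in\mathbb R^n$.*
3. *Let $\varphi_i$ be the integral of the outward conormal over $a_i^+$. Then $T=\sum\varphi_i\otimes\ell_i$ is symmetric, positive definite on $\mathbb R^4$, and not a multiple of the identity. In particular $(\ell_i)$ and $(\varphi_i)$ are bases of $\mathbb R^4$.*
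4. *With $\mathbf a=(\partial^2F)^\perp$ in a conformal coordinate, the real-analytic function $\theta(\mathbf a)$ on $S$ is not constant.*
5. *Let $G_p\subset\mathbb E$ be the stabilizer of $F(p)$ and of the tangent plane there. The Lie algebras of the groups $G_p$, $p\in P$, span that of $\mathbb E$.*

*Proof. Step 1: two Gauss maps.* Let $\mathcal T$ be the nonhyperelliptic part of the Teichmüller space of genus four, a connected complex 9-manifold. Let $\zeta=(\zeta_i)$ be the normalized holomorphic one-forms and $\varpi$ the period matrix. The canonical curve is embedded and lies on a unique quadric $\sum\mathsf q_{ij}\zeta_i\zeta_j=0$.

Classically, $\varpi$ immerses $\mathcal T$ as a hypersurface in the symmetric matrices, with tangent space $\{\sigma:\operatorname{tr}\mathsf q\sigma=0\}$. Its Gauss map is therefore $\mathcal G=[\mathsf q]\in\mathbb P^9$. For real symmetric $B$, its Gauss map in the coordinates $(\varpi-B)^{-1}$ is
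$$\mathcal G_B=[(\varpi-B)\mathsf q(\varpi-B)].$$

We claim that $d\mathcal G_B$ is invertible outside a proper analytic subset. It suffices to find one point where it is invertible. Choose $\varpi_0$ with $\mathsf q$ invertible, and put $\sigma=\varpi-\varpi_0$ and $U=(\varpi_0-B)^{-1}$. Write the hypersurface as $\operatorname{tr}\mathsf q\sigma=\mathrm{II}(\sigma)+O(\sigma^3)$. Up to an affine map, the new coordinates are $\sigma-\sigma U\sigma+O(\sigma^3)$. So we need the quadratic form
$$\mathrm{II}(\sigma)-\operatorname{tr}(\mathsf q\sigma U\sigma)$$
to be nondegenerate on the tangent space.

This holds when $U$ is a large multiple of $\mathsf q$, hence for a nonempty Zariski open set of $U$. Changes of marking add arbitrary integral symmetric matrices to $\varpi$ while preserving $\mathsf q$ and $\mathrm{II}$. The resulting matrices $U$ are Zariski dense, which proves the claim. The same claim holds for $\mathcal G$, which is $\mathcal G_0$ composed with the change of marking $\varpi\mapsto-\varpi^{-1}$.

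*Step 2: a real curve.* Intersect the quadric $\sum x_i^2=0$ in $\mathbb P^3$ with a generic real cubic close to $x_1^3$. This gives a canonical curve of genus four with a conjugation $c$. It has a basis of holomorphic forms with $\sum\omega_i^2=0$ and $c^*\omega_i=\bar\omega_i$.

The lattice $\ker(c_*+1)\subset H_1(S,\mathbb Z)$ is primitive and Lagrangian, so we may choose the marking so that the $a_i$ span it. The $a$-periods of $\omega$ are imaginary. Thus $\omega=i\mathsf A\zeta$ with $\mathsf A$ real, and $\mathsf q=\mathsf A^T\mathsf A$.

The nearby real curves form a totally real 9-dimensional submanifold of $\mathcal T$. On it, $[\mathsf q]$ is real and definite, and $B=\operatorname{Re}\varpi$ is half-integral, hence constant. By Step 1 we can move slightly within it so that $d\mathcal G$ and $d\mathcal G_B$ are invertible.

Put $F=\operatorname{Re}\int i\mathsf A\zeta$, where $\mathsf A^T\mathsf A=\mathsf q$. The Gauss map of $F$ is the canonical embedding, which gives (1). By the divergence theorem, $T$ is the integral over $S$ of the projection onto the tangent plane. Since $|\omega_1|\ll|\omega|$, we have $T_{11}\ll\operatorname{tr}T$. This gives (3).

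*Step 3: Jacobi fields.* The components orthogonal to $\mathbb R^4$ are harmonic, hence constant. So let $Y$ be a Jacobi field with values in $\mathbb R^4$.

Give $S$ the conformal structure induced by $F+tY$. The harmonic map with the same periods is $\operatorname{Re}\int i\mathsf A_t\zeta_t$, where $\mathsf A_t$ is real and $\mathsf A_t\operatorname{Im}\varpi_t$ is constant. Up to a translation it equals $F+tY+O(t^2)$, so it is conformal to first order. Hence
$$[\operatorname{Im}\varpi_t\;\mathsf q_t\;\operatorname{Im}\varpi_t]$$
is stationary at $t=0$.

Normalize $\operatorname{tr}\mathsf q=1$ and write $\dot\varpi=x+iy$. Both $ix$ and $iy$ are tangent to the real locus, so $d\mathsf q(x)$ is imaginary and $d\mathsf q(iy)$ is real. The imaginary part of the stationarity equation gives $d\mathcal G(x)=0$. The real part gives $d\mathcal G_B(iy)=0$. Thus the conformal structure is stationary in $\mathcal T$. After adding a tangent field, $Y$ is therefore harmonic, hence constant. This proves (2).

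*Step 4.* The holomorphic quartic differential $\mathbf a\cdot\mathbf a$ has zeros. It is not identically zero, since otherwise every tangent line of the canonical curve would lie in the quadric. This proves (4).

A functional annihilating the Lie algebras in (5) is a pair $(\Xi,\xi)\in\mathfrak{so}(n)\times\mathbb R^n$ with
$$\langle\Xi,\Omega\rangle=\langle\xi,\Omega F(p)\rangle\qquad\text{for all }\Omega\in\mathfrak{so}(T_p)\oplus\mathfrak{so}(T_p^\perp),$$
where $T_p$ is the tangent plane. By analytic continuation this holds on the whole cover. Periodicity gives $\xi\perp\Omega\mathbb R^4$ for all such $\Omega$, so $\xi=0$.

The normal planes in $\mathbb R^4$ span $\mathbb R^4$, so $\Xi\in\mathfrak{so}(4)$. Its self-dual and anti-self-dual parts are orthogonal to the images of the two Gauss maps $S\to\mathbb S^2$. These maps have degree three and are onto, so $\Xi=0$. ∎

### 2.2 The connector

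**Proposition 2.2.** *There is a complete minimal immersion $\mathcal C$ of a four-punctured sphere in $\mathbb R^4\subset\mathbb R^n$ such that:*

1. *$A$ vanishes nowhere. The $j$th end is a graph $d_j+g_j(w)$ over a plane $\pi_j\cong\mathbb C$, where $d_j\in\pi_j^\perp$ and*
$$g_j(w)=\operatorname{Re}(\mathbf b_j/w)+O(|w|^{-2}),\qquad\mathbf b_j\ne0 .$$
2. *The planes $\pi_1,\pi_2$ together span $\langle e_1,e_2,e_3\rangle$, and $d_1=d_2=0$.*
3. *A bounded Jacobi field is determined by its limits $\alpha_j\in\pi_j^\perp$ at the ends. These satisfy $\langle e_4,\alpha_1-\alpha_2\rangle=0$.*

*Proof.* Let $E_1,E_2,E_3\in\mathbb C^3$ satisfy $E_i\cdot E_j=\delta_{ij}$. Put
$$c_0=\tfrac12(E_1-\sqrt3e_4),\quad c_1=iE_2+E_3,\quad c_2=\tfrac12(3E_1+\sqrt3e_4),\quad c_3=iE_2-E_3 .$$
The only nonzero products are $c_0\cdot c_0=1$, $c_2\cdot c_2=3$ and $c_1\cdot c_3=-2$. Let $\mathcal C=\operatorname{Re}\Psi$, where
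$$\Psi(\zeta)=2\,\frac{c_0+c_1\zeta+c_2\zeta^2+c_3\zeta^3}{\zeta^4-1}.$$
Then
$$-\tfrac12(\zeta^4-1)^2\Psi'=4\zeta^3c_0+(3\zeta^4+1)c_1+2\zeta(\zeta^4+1)c_2+\zeta^2(\zeta^4+3)c_3 .$$
This vector is null and nowhere zero. The Wronskians of its first two coefficients and of its middle two are $12\zeta^2(\zeta^4-1)$ and $2(3\zeta^4-1)(\zeta^4-1)$. Its top degrees are 6 and 5. So $\mathcal C$ is a minimal immersion, also at $\infty$, and its Gauss map branches only at the ends, where it branches simply. This gives (1).

Label the ends $(q_j)=(1,-1,i,-i)$ and write $\Psi=\sum a_j/(\zeta-q_j)$. The Laurent expansions show that, up to a common translation, the asymptotic complex lines of $\Psi$ are
$$\mp E_3+\mathbb C(E_1\pm iE_2)\ \text{ at }\pm1,\qquad \pm E_2+\mathbb C(\sqrt3e_4+E_1\mp2iE_3)\ \text{ at }\pm i. \tag{2.1}$$
In particular $s_{jk}=a_j\cdot a_k\ne0$ for $j\neq k$.

*Bounded Jacobi fields.* The index form $\int|(dY)^\perp|^2-|(dY)^\top|^2$ is conformally invariant and depends only on the Gauss map. So $J$ is conformal to a smooth self-adjoint elliptic operator $\hat J$ on the sphere, and bounded Jacobi fields extend smoothly. We claim that they are exactly the fields
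$$(\operatorname{Re}(\lambda\Psi)+b)^\perp,\qquad\lambda\in\mathbb C,\ b\in\mathbb R^n. \tag{2.2}$$

It suffices to treat fields $Y$ with values in $\mathbb R^4$. Such a field changes the conformal structure by a smooth Beltrami differential, a constant multiple of $\overline{Y\cdot\Psi''}/|\Psi'|^2$. This is divisible by $(\zeta-q_j)^2$ at each end. Solving a $\bar\partial$-equation on the sphere gives a smooth vector field $V\partial_\zeta$ such that the variation $Y+\operatorname{Re}(V\Psi')$ is conformal, hence harmonic.

Near $q_j$, the function $V$ is holomorphic up to $O(|\zeta-q_j|^2)$. Comparing principal parts shows that, up to a constant, the variation is the real part of the $t$-derivative of
$$\sum_j\frac{(1+t\lambda_j)a_j}{\zeta-q_j-t\dot q_j}$$
for some $\lambda_j,\dot q_j\in\mathbb C$. This family is null to first order.

Put $q_{jk}=q_j-q_k$. Nullity says that $\sum_{k\neq j}s_{jk}q_{jk}^{-2}=\sum_{k\neq j}s_{jk}q_{jk}^{-3}=0$, that is,
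$$s_{jk}:s_{jl}:s_{jm}=q_{jk}^3q_{lm}:q_{jl}^3q_{mk}:q_{jm}^3q_{kl}.$$
Hence $s_{12}s_{34}/(s_{13}s_{24})$ is the fourth power of a cross-ratio. It is unaffected by the $\lambda_j$, so the cross-ratio is stationary. After changing $V$ by a holomorphic field we have $\dot q_j=0$. The displayed ratios then force all $\lambda_j$ to be equal. This proves (2.2).

*Choice of $E_i$.* The limits of (2.2) all vanish exactly when the four asymptotic planes of $\operatorname{Re}(\lambda\Psi)+b$ contain the origin. If $\lambda=0$, this means $b\in\bigcap\pi_j=0$. To exclude $\lambda\ne0$, take $t\ne0$ and
$$E_1=\cosh t\,e_1+i\sinh t\,e_2,\qquad E_2=-i\sinh t\,e_1+\cosh t\,e_2,\qquad E_3=e_3 .$$
Suppose that $x$ lies in the real part of $\lambda$ times each line in (2.1). The first two lines give $x_4=0$ and $x_3=\mp\operatorname{Re}\lambda$, so $x_3=0$ and $\lambda=i\mu$ with $\mu$ real. The last two then give $x=\pm\mu\sinh t\,e_1$ for both signs. So $\lambda=0$.

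Thus the map from $(\lambda,b)$ to the limits is injective. This persists under a small complex rotation of $(E_i)$ that makes $E_3$ non-real. The first two asymptotic planes are then non-parallel and lie in one hyperplane $x_4=\text{const}$ of $\mathbb R^4$. Moving the origin to a common point gives (2). The identity in (3) follows from (2.1) and (2.2). ∎

Let $\mathcal D\subset\bigoplus_j\pi_j^\perp$ be the space of limits of bounded Jacobi fields. Let $\Pi$ be the orthogonal projection onto its orthogonal complement $\mathcal F$. Apply the Fredholm alternative for $\hat J$ to point sources at the ends. It gives a symmetric operator $\mathsf S$ on $\mathcal F$, the regular part of the Green function, with the following property. If
$$\beta\in\mathcal F,\qquad\Pi\alpha=\mathsf S\beta, \tag{2.3}$$
then there is a unique Jacobi field with expansions $\alpha_j+\beta_j\log|w|+O(|w|^{-1}\log|w|)$ at the ends.

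## 3. Closed surfaces that are almost minimal

Let $\mathsf H_i$ be the horizontal vector field on $Z$ that projects to $z\ell_i$ at the frame $z$. It is divergence free. A function $\Omega:Z\to\mathfrak{so}(n)$ defines a vertical field $\Omega^*$.

**Lemma 3.1.** *Let $w:Z\to\mathbb R^n$ be smooth, with $\int_Z\langle X,zw\rangle=0$ for every Killing field $X$ of $M$. Then there are smooth $\lambda:Z\to\mathbb R$ and $\Omega_i:Z\to\mathfrak{so}(n)$ with*
$$\operatorname{div}(\lambda\mathsf H_i+\Omega_i^*)=0,\qquad\sum_i(\Omega_i+\mathsf H_i\lambda)\varphi_i=w .$$

*Proof.* First consider, on one fibre $Z_x$, the system
$$\sum\Omega_i\varphi_i=w',\qquad\operatorname{div}\Omega_i^*=h_i. \tag{3.1}$$
The first equation is algebraic and always solvable. On its kernel, the second has surjective symbol. Indeed, the dual statement is that $q_i\xi=u\wedge\varphi_i$ for all $i$, with $0\ne\xi\in\Lambda^2\mathbb R^n$, forces $u=0$ and $q=0$. This holds because the four $\varphi_i$ are independent.

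So (3.1) is solvable exactly when $\int\langle u,w'\rangle+\sum q_ih_i=0$ for all smooth solutions $(u,q)$ of
$$\Omega^*q_i=\langle u,\Omega\varphi_i\rangle\qquad\text{for all }\Omega\in\mathfrak{so}(n).$$
The solution operator commutes with left translations, so it preserves smoothness in $x$.

To find these $(u,q)$, take linear combinations so that $\varphi_i=e_i$. Then $q_i$ is a function of $ze_i$, and $u_a=dq_i(ze_i)[ze_a]$ for $a\ne i$. Use this for two values of $i$. Since $n\ge4$, the two stabilizers $SO(n-2)$ generate $SO(n-1)$, so $u_a$ depends only on $ze_a$. It is linear on every equator, hence linear: $u_a=\langle X_a,ze_a\rangle$. The same formula shows that $X_a$ does not depend on $a$. Thus $u=z^{-1}X$ and $q_i=\langle X,z\varphi_i\rangle+\text{const}$.

Apply this with $h_i=-\mathsf H_i\lambda$ and $w'=w-\sum(\mathsf H_i\lambda)\varphi_i$. The solvability conditions become
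$$\operatorname{div}\int_{Z_x}\lambda\,z\ell_i=0,\qquad2\operatorname{div}\int_{Z_x}\lambda\,zTz^{-1}=\int_{Z_x}zw .$$
The field on the far right is orthogonal to the Killing fields. Hence it is the divergence of a smooth symmetric tensor.

By Proposition 2.1(3), the conjugates of $T$ span the symmetric matrices. So the second condition is satisfied by some $\lambda=\langle\Theta,zTz^{-1}\rangle$, with $\Theta$ a smooth symmetric tensor. For such $\lambda$ the first integral vanishes by Schur's lemma. ∎

**From now on, lengths are measured in the metric $\varepsilon^{-2}g$.** For $z\in Z_x$ we use the chart $\exp_z(y)=\exp^g_x(\varepsilon zy)$. In it the metric is $\delta+O(\varepsilon^2|y|^2)$ and is smooth in $\varepsilon$.

**Proposition 3.2.** *For each $m\geq2$ there are volume-preserving diffeomorphisms $\Phi_i$ of $Z$ and maps $f(z,p)=\exp_zF_\varepsilon(z,p)$, defined for $p$ near $P$ and smooth in $(z,p,\varepsilon)$, such that $F_0=F$,*
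$$f(z,t_ip)=f(\Phi_iz,p)\quad\text{for }p\text{ near }a_i^-, \tag{3.2}$$
*and each $f(z,\cdot)$ has $H=O(\varepsilon^m)$ with all derivatives.*

*Proof.* We induct on $m$, keeping $\Phi_i$ within $O(\varepsilon^2)$ of the time-$\varepsilon$ flow of $\mathsf H_i$. The transition map $\exp_z^{-1}\exp_{\Phi_iz}$ is then $y+\ell_i+O(\varepsilon)$, with derivative $I+O(\varepsilon^2)$. If (3.2) holds up to $O(\varepsilon^l)$, a cutoff near $a_i^+$ makes it exact and changes $F_\varepsilon$ by $O(\varepsilon^l)$. Applying this to $F$ and the flows themselves settles $m=2$.

Suppose that $H=\varepsilon^mh(z,p)+O(\varepsilon^{m+1})$. By (3.2), $h(z,\cdot)$ is a normal field on $S$. Put $w(z)=\int_Sh(z,\cdot)\in\mathbb R^n$.

If $w=0$, Proposition 2.1(2) lets us solve $Jv=-h$ on $S$. Adding $\varepsilon^mv$ and restoring (3.2) then completes the step. It remains to arrange $w=0$.

For a Killing field $X$, the first variation formula gives $\int_P\langle H,X\rangle=\int_{\partial P}\langle X,\eta\rangle$, where $\eta$ is the conormal. After integration over $Z$ the boundary terms cancel, by (3.2) and volume preservation. So Lemma 3.1 applies to $-w$. Compose $\Phi_i$ with the time-$\varepsilon^m$ flow of $\lambda\mathsf H_i+\Omega_i^*$, and add $\varepsilon^{m-1}\lambda F$ to $F_\varepsilon$.

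The transition map changes by $\varepsilon^{m-1}\lambda\ell_i+O(\varepsilon^m)$, and its derivative by $\varepsilon^m\Omega_i+O(\varepsilon^{m+1})$. Thus (3.2) holds up to $O(\varepsilon^m)$, and we restore it. Since dilations preserve minimality, we still have $H=O(\varepsilon^m)$.

We compute the change in $\int_PH$ in the chart. This integral is $\int_{\partial P}\eta$ plus a Christoffel term, and the latter changes by $O(\varepsilon^{m+1})$. The inward flux through $a_i^-$ changes by
$$\Delta_i(z)=\varepsilon^{m-1}\lambda(z)\varphi_i+O(\varepsilon^m).$$
By (3.2), the outward flux through $a_i^+$ changes by $\Delta_i(\Phi_iz)+\varepsilon^m\Omega_i\varphi_i+O(\varepsilon^{m+1})$. So $w$ changes by $\sum(\Omega_i+\mathsf H_i\lambda)\varphi_i=-w$. ∎

### Closing up

Fix $m=300n$ and set
$$\tau=\varepsilon^{100n},\qquad L=\log(1/\tau),\qquad s=L^{-3}.$$
Partition $Z$, with a fixed metric, into sets $Z_v$ $(v\in V)$ of equal measure and diameter at most $\tau^4$. This can be done with $N=|V|\le\tau^{-C(n)}$ [GL]. Let $v(z)$ be the index of the set containing $z$, and pick $z_v\in Z_v$.

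By Hall's marriage theorem there are permutations $\sigma_i$ of $V$ such that $\Phi_iZ_v$ meets $Z_{\sigma_iv}$. Take copies $P_v$ of $P$, called *pieces*, and glue $a_i^+\subset P_v$ to $a_i^-\subset P_{\sigma_iv}$. After changes of size $O(\tau^3)$, the maps $f(z_v,\cdot)$ fit together. We obtain a closed immersed surface $\Sigma$, possibly disconnected, with uniformly bounded geometry and
$$H=O(\tau^3)\quad\text{with all derivatives.}$$

Choose a smooth adapted frame along $F|_P$. By Gram–Schmidt it gives a frame $\Gamma_p(z)$ at $f(z,p)$ that takes $\pi_0$ to the tangent plane. At $\varepsilon=0$, the map $\Gamma_p:Z\to Z$ is a rotation of the fibres. Therefore
$$\Gamma_p\text{ is a diffeomorphism with Jacobian }1+O(\varepsilon). \tag{3.3}$$
In particular, the tangent planes of $\Sigma$ equidistribute as $\varepsilon\to0$.

## 4. A random network of connectors

Let $k=\lceil\kappa L\rceil$, where the large constant $\kappa$ will be fixed in §5.3. Until then, constants are independent of $\kappa$ unless marked. "With high probability" and $o(1)$ refer to $\varepsilon\to0$ with all constants fixed.

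### 4.1 Construction

Choose independent uniformly distributed *sites* $p_{aj}\in P$, for $1\le a\le k$ and $1\le j\le4$. Their empirical measure converges in probability to normalized area. With high probability, they are at distance at least $L^{-2}$ from each other and from any fixed finite union of curves, including $\partial P$. Also, with high probability,
$$|\theta(\mathbf a(p_{aj}))-\theta(\mathbf b_j)|\ge L^{-C},\qquad\sup_x\frac1k\sum_{a,j}\log^2\big(d(x,p_{aj})+s\big)\le C. \tag{4.1}$$
The first bound follows from Proposition 2.1(4), since a nonzero real-analytic function has modulus below $t$ on a set of measure $O(t^c)$. The second is Hoeffding's inequality on an $s$-net.

Choose $\rho_j\in SO(n)$ with $\rho_j\pi_0=\pi_j$. For $o\in Z$, let $o_j$ be the frame obtained by parallel transport of $o$ to $\exp_o(\tau d_j)$, followed by right multiplication by $\rho_j$. The map $o\mapsto o_j$ preserves volume.

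For each *round* $a=1,\dots,k$, take an independent Poisson process on $Z\times G_0^4$, with uniform intensity of total mass $N$. For a point $e=(o,\gamma_1,\dots,\gamma_4)$ of this process put
$$z_j=\Gamma_{p_{aj}}^{-1}(o_j\gamma_j).$$
The $j$th *foot* of $e$ is the point $p_{aj}$ of the piece $P_{v(z_j)}$. Up to $O(\tau^2)$, the surface $\Sigma$ is tangent there to the $j$th asymptotic plane of $\tau\mathcal C$, in the chart $\exp_o$.

Discard every point that shares a foot with another. The remaining points are the *connectors*. By (3.3), a given point survives with probability at least $e^{-5}$. The rounds, including their sites, are independent and identically distributed.

Let $\mathsf G_{vv'}$ be the number of ordered pairs of distinct feet of one connector that lie in $P_v\times P_{v'}$. The symmetric matrix $\mathsf G$ has row sums at most $12k$.

**Lemma 4.1 (small sets expand).** *For each $\delta>0$ there is $c=c(\delta,\kappa)>0$ such that, with high probability, every $E\subset V$ with $|E|\le c\,\varepsilon^nN$ satisfies*
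$$\langle1_E,\mathsf G1_E\rangle\le\delta L|E|.$$

*Proof.* Condition on the sites, and identify $E$ with $\bigcup_{v\in E}Z_v$. Let $\mathsf P_p$ be conditional expectation on $L^2(Z)$ given the tangent plane of $f(z,\cdot)$ at $p$, as a point of $\mathrm{Gr}$. Up to a density $1+O(\varepsilon)$, it averages over the points $\Gamma_p^{-1}(\Gamma_p(z)\gamma)$, $\gamma\in G_0$.

Let $\mathsf P$ be the mean of $\mathsf P_p$ over the sites. By Cauchy–Schwarz, the expected number of Poisson points with two feet in $E$ is at most $CkN\langle\mathsf P1_E,1_E\rangle$.

Put $l=\dim\mathbb E$. The chart $\exp_z$ identifies frames near $z$ with elements of $\mathbb E$. As $\varepsilon\to0$, the endpoint of $l$ averaging steps starting from $z$ converges smoothly, and uniformly in $z$, to the product map
$$G_{p_1}\times\dots\times G_{p_l}\to\mathbb E .$$
By Proposition 2.1(5), this map is a submersion at the identity for some $(p_i)$. By analyticity, it is a submersion almost everywhere for almost every $(p_i)$.

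Restrict to a compact set of such parameters whose interior has nearly full measure. On this set the endpoint has bounded density with respect to Haar measure. Hence for each $\delta'>0$, with high probability,
$$\mathsf P^l1_E\le\delta'+C_{\delta'}\varepsilon^{-n}|E|/N\qquad\text{for all }E.$$

The operator $\mathsf P$ is positive semidefinite, so Jensen's inequality gives
$$\langle\mathsf P1_E,1_E\rangle\le(\sup\mathsf P^l1_E)^{1/l}\,|E|/N.$$
Thus the number of points with two feet in $E$ is Poisson with mean at most $\delta''L|E|$, where $\delta''$ can be made arbitrarily small by choosing $c$. It exceeds $\delta L|E|/12$ with probability at most $(12e\delta''/\delta)^{\delta L|E|/12}$. Since $\log N\le CL$, this is at most $N^{-2|E|}$ for small $\delta''$. Now sum over $E$. ∎

### 4.2 Springs

For a foot $p$, let $D_p\subset\Sigma$ be the disc of radius $s$ about $p$, and let $\mu_p$ be the uniform probability measure on $\partial D_p$. For a normal field $u$, let $\bar u(p)$ be the value at $p$ of the Jacobi field on $D_p$ with the same boundary values as $u$. In a chart, $\bar u(p)=\int(I+O(s))u\,d\mu_p$. Let $\bar\delta_p$ be the distribution $u\mapsto\bar u(p)$.

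Let $\mathsf g_p$ be the Dirichlet Green function of $J$ on $D_p$, extended by zero. We normalize it so that, with $r=d(\cdot,p)$,
$$\mathsf g_p\beta=\beta\log(r/s)+\mathsf R_p\beta+O\big(|\beta|\tfrac rs\log\tfrac{2s}r\big),\qquad J\mathsf g_p\beta=2\pi(\delta_p-\bar\delta_p)\beta. \tag{4.2}$$
Here $\mathsf R_p$ is symmetric and bounded.

For a connector $e$, identify the normal spaces at its feet isometrically with the spaces $\pi_j^\perp$, using the chart $\exp_o$. Let $\bar u_e$ and $\mathsf R_e$ collect the values at the four feet. Define
$$K_e=2\pi\big(\log(s/\tau)+\mathsf S-\Pi\mathsf R_e\big)\big|_{\mathcal F}^{-1}\,\Pi .$$
This operator is symmetric and comparable to $\Pi/L$. We will see in §6 that the Jacobi operator of the glued surface reduces to
$$\mathcal Au=Ju-\sum_e\ \sum_{p\text{ foot of }e}\bar\delta_p\,(K_e\bar u_e)_p .$$

Global integrals and norms are taken with respect to probability measures. The quadratic form of $-\mathcal A$ is $\mathcal E=Q+B$, where
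$$Q(u)=-\langle Ju,u\rangle,\qquad B(u)=\frac1{\operatorname{Area}\Sigma}\sum_e\langle K_e\bar u_e,\bar u_e\rangle .$$
Put $\|u\|_*^2=\|u\|_{H^1}^2+B(u)$. Then
$$\mathcal E(u)\ge\|u\|_*^2-C\|u\|^2. \tag{4.3}$$

We need a trace estimate. On $P_v$, view $u$ as $\mathbb R^n$-valued through the chart $\exp_{z_v}$. Divide $P$ into cells uniformly bi-Lipschitz to discs of a fixed radius $\rho$. Let $\hat u$ be the function given by the cell averages of $u$. The potential estimate and Cauchy–Schwarz give
$$|u-\hat u|^2(y)\le C\Big(\int_{\rm cell}\frac{|du(x)|}{d(x,y)}\,dx\Big)^2\le\frac C{|\log\rho|}\int_{\rm cell}|du(x)|^2\log^2d(x,y)\,dx .$$
Integrate this in $y$ against the measures $\mu_p$ and use (4.1). For any $\omega>0$ and a suitable $\rho$, we get on each piece
$$\int_{P_v}|u-\hat u|^2+\frac1k\sum_{p\in P_v}|\bar u(p)-\hat u(p)|^2\le\omega\|u\|_{H^1(P_v)}^2. \tag{4.4}$$
The same argument with one fixed $\rho$ gives
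$$\frac1k\sum_{p\in P_v}\int|u|^2d\mu_p\le C\|u\|^2_{H^1(P_v)}. \tag{4.5}$$

## 5. Inverting the spring operator

### 5.1 Ambient vector fields

For a vector field $X$ on $M$, let $\mathsf D_X$ be the symmetric part of $\nabla X$. A ring denotes a trace-free part. For a plane $\pi$ with orthonormal basis $(\epsilon_i)$, the second variation integrand of area along $X$ is
$$q_\pi(X)=\sum_i\big(|\nabla_{\epsilon_i}X|^2-\langle R(X,\epsilon_i)\epsilon_i,X\rangle\big)-2\big|(\mathsf D_X|_\pi)^\circ\big|^2 .$$
Define a self-adjoint operator $\mathcal L$ by $\langle\mathcal LX,X\rangle=\int_{\mathrm{Gr}}q_\pi(X)$. Integration by parts gives
$$\mathcal LX=-\operatorname{mean}_\pi(\operatorname{tr}_\pi\nabla^2X)^\perp+O(\varepsilon^2|X|),$$
so $\mathcal L$ is strongly elliptic. It is $\varepsilon^2$ times a fixed operator on $(M,g)$.

The identity $\int|\nabla X|^2-\operatorname{Ric}(X,X)=\int2|\mathsf D_X|^2-(\operatorname{div}X)^2$ gives
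$$\langle\mathcal LX,X\rangle=c_n\|\mathring{\mathsf D}_X\|^2-\tfrac{2(n-2)}{n^2}\|\operatorname{div}X\|^2. \tag{5.1}$$
Thus $\ker\mathcal L$ contains the space $\mathcal K$ of Killing fields, and contains no other field with $\mathring{\mathsf D}_X=0$.

For $R\ge1$, let $\mathcal X_R$ be the span of the eigenfields of $\mathcal L$ with eigenvalue at most $R^2$. Put $|X|_1^2=\|\nabla X\|^2+\varepsilon^2\|X\|^2$. For $X\in\mathcal X_R$ and $j\ge1$, elliptic estimates give
$$\|\nabla^jX\|\le C_{R,j}|X|_1,\qquad\|X\|_{C^j}\le C_{R,j}\varepsilon^{-n/2}\|X\|.$$
So for these fields, errors of size $\tau\|X\|_{C^j}$ are negligible.

On each component of $\Sigma$, the second variation formula identifies $Q(X^\perp)$ with the integral of $q_\pi(X)$, up to $O(\tau^3)\|X\|_{C^1}^2$. By (3.3), for $X,Y\in\mathcal X_R$,
$$\begin{aligned}\langle X^\perp,Y^\perp\rangle&=\tfrac{n-2}n\langle X,Y\rangle+o(1)\|X\|\|Y\|,\\ Q(X^\perp,Y^\perp)&=\langle\mathcal LX,Y\rangle+o(1)|X|_1|Y|_1.\end{aligned} \tag{5.2}$$
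Up to $O(\tau^3)\|X\|_{C^1}$ we also have
$$JX^\perp=\Big(\operatorname{tr}_\pi\nabla^2X+\sum R(X,\epsilon_i)\epsilon_i\Big)^\perp-2\sum\mathsf D_X(\epsilon_i,\epsilon_j)A(\epsilon_i,\epsilon_j). \tag{5.3}$$

The values of $X^\perp$ at the four feet of a connector lie in $\mathcal D=\ker K_e$, up to $O(\tau)\|X\|_{C^1}$. They differ from the values $\overline{X^\perp}(p)$ by $O(s^2)\sup_{D_p}|JX^\perp|$. Using the Sobolev inequality on unit balls, we obtain for $X\in\mathcal X_R$
$$\|JX^\perp\|+\|\mathcal LX\|\le C_R|X|_1,\qquad B(X^\perp)=o(1)|X|_1^2. \tag{5.4}$$
The right side of (5.3) vanishes for Killing fields, so
$$|\mathcal E(X^\perp,u)|\le C_\kappa\tau\|X\|\|u\|_*\qquad(X\in\mathcal K). \tag{5.5}$$

### 5.2 The springs force a deformation to be ambient

**Lemma 5.1.** *Let $u\in L^2(SO(n)\times P;\mathbb R^n)$ satisfy $u(o,p)\perp o\pi_0$. Put*
$$\sigma^2=\mathbf E\,\big\langle oe_4,\ u(o\rho_1\gamma_1,p_1)-u(o\rho_2\gamma_2,p_2)\big\rangle^2,$$
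*where $o\in SO(n)$, $\gamma_j\in G_0$ and $p_j\in P$ are independent and uniform. Then $\|u-X^\perp\|\le C\sigma$ for some $X\in\mathbb R^n$ depending linearly on $u$.*

*Proof.* Let $U(\pi)$ be the conditional mean of $u$ given the plane $\pi=o\pi_0$. Put $f_j(o)=\langle oe_4,U(o\pi_j)\rangle$. By independence,
$$\sigma^2=\tfrac2{n-2}\|u-U\|^2+\|f_1-f_2\|^2 .$$
The function $f_j$ is right-invariant under the stabilizer $SO(2)\times SO(n-3)$ of $(\pi_j,e_4)$. By Proposition 2.2(2), these two groups generate the stabilizer $SO(n-1)$ of $e_4$ in boundedly many steps. Hence $f_1$ is within $C\sigma$ in $L^2$ of a function $h(oe_4)$.

So $h(\nu)=\langle\nu,U(\pi)\rangle+O(\sigma)$ in $L^2$, for a random plane $\pi$ and a random unit vector $\nu\perp\pi$. Choose a random orthonormal pair $\nu,\nu'$ and a random plane $\pi$ orthogonal to both. Then, for each $t$,
$$h(\cos t\,\nu+\sin t\,\nu')+h(\cos t\,\nu-\sin t\,\nu')=2\cos t\,h(\nu)+O(\sigma)\quad\text{in }L^2 .$$
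Average over $\nu'$ and integrate against $\cos t\,\sin^{n-2}t\,dt$ on $[0,\pi]$. This gives $h(\nu)=\langle X,\nu\rangle+O(\sigma)$, where $X=n\,\mathbf E[h(\nu)\nu]$. Hence $\|U-X^\perp\|\le C\sigma$. ∎

**Lemma 5.2.** *For each $\delta>0$ there are $R(\delta)$ and $\kappa(\delta)$ with the following property. If $\kappa\ge\kappa(\delta)$, then with high probability every normal field $u\in H^1(\Sigma)$ satisfies*
$$\inf_{X\in\mathcal X_{R(\delta)}}\|u-X^\perp\|\le\delta\|u\|_* .$$

*Proof.* Transplant an $\mathbb R^n$-valued function $u$ on $V\times P$ to the vector field $u^*(z,p)=d\exp_z\big(u(v(z),p)\big)$ along $f$. Fix a small $\omega>0$ and cells as in (4.4). The cellwise constant functions form a space of dimension $D\le C_\omega N$. On it, round $a$ defines the quadratic form
$$\mathsf B_a(\hat u)=\frac1N\sum_{e\text{ in round }a}\big\langle oe_4,\ \hat u^*(z_1,p_{a1})-\hat u^*(z_2,p_{a2})\big\rangle^2 .$$
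All three vectors lie at the same point, because $d_1=d_2=0$.

No foot is used twice, so $0\le\mathsf B_a\le C_\omega\|\cdot\|^2$. By the matrix Hoeffding inequality [T, Theorem 1.3],
$$\Pr\Big(\Big\|\frac1k\sum_a\mathsf B_a-\mathbf E\mathsf B_1\Big\|>\omega\Big)\le2D\,e^{-k\omega^2/8C_\omega^2}.$$
This tends to zero if $\kappa$ is large, since $\log N\le CL$.

Now use Mecke's formula, the lower bound on the survival probability, and Lemma 5.1 on each fibre of $Z$. They give a field $X\in L^2(TM)$ with
$$\|(\hat u^*-X)^\perp\|^2_{Z\times P}\le C\,\mathbf E\mathsf B_1(\hat u).$$
By Proposition 2.2(3), $(e_4,-e_4,0,0)\in\mathcal F$. Together with (4.4), this bounds $\frac1k\sum\mathsf B_a(\hat u)$ by $C(B(u)/\kappa+\omega\|u\|_{H^1}^2)$. Therefore
$$\|u^*-X^\perp\|^2_{Z\times P}\le C(\omega+\kappa^{-1})\|u\|_*^2. \tag{5.6}$$

It remains to remove the component $X'$ of $X$ orthogonal to $\mathcal X_R$. Put $Y=\mathcal L^{-1}X'$, so that $\|Y\|_{H^2}\le C\|X'\|$ and $\|\nabla Y\|\le C\|X'\|/R$. Let $\chi$ be a fixed bump function of mean one in the interior of $P$. By (3.3),
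$$\|X'\|^2=\langle X,\mathcal LY\rangle=-\int_{Z\times P}\chi\,\langle X^\perp,\operatorname{tr}_\pi\nabla^2Y\rangle+O(\varepsilon)\|X\|\|X'\| .$$
Replace $X^\perp$ by $u^*$ using (5.6), and integrate by parts on each copy of $P$. This gives
$$\|X'\|\le C\big(R^{-1}+\omega^{1/2}+\kappa^{-1/2}+\varepsilon\big)\|u\|_* .$$
So $u^*$ is close to the normal part of $X-X'\in\mathcal X_R$. This estimate transfers from $Z\times P$ to $\Sigma$ with negligible error. ∎

### 5.3 The energy estimate

Choose $c_1>0$ so that $\langle\mathcal LX,X\rangle\ge2c_1|X|_1^2$ on the span of the positive eigenfields, and so that
$$\langle\mathcal LX,X\rangle\ge2c_1|X|_1^2-C\varepsilon^2\|X\|^2\quad\text{for all }X.$$

We now fix the constants, in this order. Take $\delta$ small in terms of the constants that do not depend on $\kappa$, and put $R=R(\delta)$. Take $\delta'$ small in terms of $R$ and $c_1$. Take $\kappa\ge\kappa(\delta),\kappa(\delta')$. From here on, constants may depend on $\kappa$. We use only finitely many of the high-probability events, and fix a network for which they all hold.

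Let $\psi$ be a cutoff function on $\Sigma$ that vanishes on the discs $D_p$ and equals one outside their doubles. Put
$$\mathcal H=\{u\in H^1:\langle u,\psi X^\perp\rangle=0\text{ for all }X\in\mathcal K\}.$$

**Proposition 5.3.** *The form $\mathcal E$ is nondegenerate on $(\mathcal H,\|\cdot\|_*)$, with inverse bounded by $C\varepsilon^{-2}$.*

*Proof. A positive subspace.* Let $\mathcal W$ consist of the fields $w\in H^1$ that are $L^2$-orthogonal to $X^\perp$ for all $X\in\mathcal X_R$. By Lemma 5.2 and (4.3), $\mathcal E(w)\ge\frac12\|w\|_*^2$ on $\mathcal W$.

For $X\in\mathcal X_R$ and $w\in\mathcal W$, we have $Q(X^\perp,w)=\langle\eta,w\rangle$, where
$$\eta=-JX^\perp-\tfrac n{n-2}(\mathcal LX)^\perp .$$
By (5.4), $\|\eta\|\le C_R|X|_1$. By (5.2), $\langle\eta,Y^\perp\rangle=o(1)|X|_1\|Y\|$ for all $Y\in\mathcal X_{R(\delta')}$. Approximate $w$ by such a $Y^\perp$ using Lemma 5.2, and use (5.4) for the spring term. This gives
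$$|\mathcal E(X^\perp,w)|\le(C_R\delta'+o(1))|X|_1\|w\|_*.$$
Hence
$$\mathcal E(X^\perp+w)\ge\langle\mathcal LX,X\rangle-c_1|X|_1^2+\tfrac14\|w\|_*^2. \tag{5.7}$$

Let $H_+$ consist of the fields $X^\perp+w$, with $w\in\mathcal W$ and $X$ in the positive part of $\mathcal X_R$. Then $\mathcal E\ge c\varepsilon^2\|\cdot\|_*^2$ on $H_+$.

*A negative subspace.* Let $\mathcal X_-$ be the orthogonal complement of $\mathcal K$ in the span of the nonpositive eigenfields. It is a finite-dimensional space independent of $\varepsilon$. For $X\in\mathcal X_-$, formula (5.3) gives $\|JX^\perp\|_{C^1}\le C\varepsilon\|X\|$. Averaging over frames, it also gives
$$\|JX^\perp\|^2=c\|\mathring{\mathsf D}_X\|^2+o(\varepsilon^2)\|X\|^2,\qquad c>0 .$$
Thus, for fixed $t>0$,
$$\mathcal E(X^\perp+tJX^\perp)\le\langle\mathcal LX,X\rangle-2ct\|\mathring{\mathsf D}_X\|^2+(Ct^2+o(1))\varepsilon^2\|X\|^2 .$$
The first two terms are nonpositive, and by (5.1) they vanish together only for $X=0$. So for small fixed $t$, these fields form a space $H_-$ of dimension $\dim\mathcal X_-$ on which $\mathcal E\le-c\varepsilon^2\|\cdot\|_*^2$.

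*Conclusion.* Project $H_\pm$ into $\mathcal H$ along the normal parts of Killing fields. By (5.5), the projection is injective on each and preserves both inequalities. Since $H_+$ has codimension $\dim\mathcal X_-+\dim\mathcal K$, the two images are complementary in $\mathcal H$. Testing $u_++u_-$ against $u_+-u_-$ proves the proposition. ∎

### 5.4 The pointwise estimate

Passing directly from $L^2$ to $L^\infty$ would lose a factor $N^{1/2}$, which is far too large. Lemma 4.1 avoids this loss.

**Proposition 5.4.** *For every bounded normal field $h$ there are a normal field $u$ and $X\in\mathcal K$, both linear in $h$, with*
$$\mathcal Au=h+\psi X^\perp,\qquad\sup|u|+\sup|X|\le\varepsilon^{-n-3}\sup|h| .$$

*Proof.* Let $\sup|h|=1$. Proposition 5.3 gives a solution with $\|u\|_*\le C\varepsilon^{-2}$. Testing against $X^\perp$ and using (5.5) gives $\sup|X|\le C$.

*Step 1: a discrete inequality.* Let $\mathsf N_{vv'}=1$ if the pieces $P_v,P_{v'}$ are equal or adjacent in $\Sigma$, and $0$ otherwise. Its row sums are at most $9$. Let $U_v$ be the union of $P_v$ and its neighbours. Using unnormalized local integrals, put
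$$y_v=\sup_{P_v}|u|^2,\qquad x_v=\delta^{-2}\|u\|_{L^2(P_v)}^2+\|u\|^2_{H^1(P_v)},\qquad b_v=1+\frac1L\sum|\bar u(p')|^2 .$$
The last sum is over pairs $(p,p')$ of distinct feet of one connector with $p\in P_v$. Thus $b\le1+CL^{-1}\mathsf Gy$.

The Green representation on $U_v$, Cauchy–Schwarz, (4.1) and (4.5) give
$$y\le C\,\mathsf N(x+b). \tag{5.8}$$
In particular, the mean of $y$ is at most $C\varepsilon^{-4}$.

Let $B_0$ be obtained from $B$ by keeping only the four diagonal blocks of each $K_e$, and put $\mathcal E_0=Q+B_0$. Since $K_e\geq0$, we have $B\le4B_0$.

A field $w$ supported in $U_v$ is almost orthogonal to all $X^\perp$ with $X\in\mathcal X_R$, because $\varepsilon^{-n}/N\to0$. So Lemma 5.2 gives $\|w\|\le2\delta\|w\|_*$. It follows that
$$\delta^{-2}\|w\|^2+\|w\|_{H^1}^2\le C_1\mathcal E_0(w),$$
with $C_1$ independent of $\delta$ and $\kappa$.

Take $w=\phi u$, where $\phi$ is a fixed cutoff equal to one on $P_v$ and supported in $U_v$. In unnormalized form, (4.5) gives
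$$\mathcal E_0(\phi u)=\mathcal E_0(u,\phi^2u)+\int|\nabla\phi|^2|u|^2+O(s)\|u\|^2_{H^1(U_v)} .$$
By the equation for $u$ and (4.5), the first term on the right is at most $C(\mathsf Nb)_v^{1/2}\|\phi u\|_{H^1}$. The second is at most $C_2\delta^2(\mathsf Nx)_v$, with $C_2$ independent of $\delta$ and $\kappa$. Since $\delta$ is small, we get
$$x\le\tfrac1{18}\mathsf Nx+C\,\mathsf Nb.$$
Iterating this and using (5.8), we obtain
$$y\le C_0+\mathsf Ty,\qquad\mathsf T=\frac CL\sum_{j\ge0}(\mathsf N/18)^j\,\mathsf G. \tag{5.9}$$

*Step 2: level sets.* The nonnegative matrix $\mathsf T$ has row and column sums at most a constant $\lambda\ge1$. Truncate the series and apply Lemma 4.1 to a bounded neighbourhood of $E\cup E'$. This shows that for each $\gamma>0$ there is $c_\gamma>0$ such that
$$\langle1_E,\mathsf T1_{E'}\rangle\le\gamma(|E|+|E'|)\quad\text{whenever }|E|,|E'|\le c_\gamma\varepsilon^nN. \tag{5.10}$$

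Fix $q\ge2$, depending only on $n$, with $N^{1/q}\le\varepsilon^{-1}$. Put $a=8\lambda$ and $\gamma=(16a)^{-1}(4\lambda)^{-q}$. Let $E_t=\{y>t\}$. By the bound on the mean of $y$, there is $t_0=C\varepsilon^{-n-4}\geq C_0$ such that $|E_t|\le c_\gamma\varepsilon^nN$ for $t\ge t_0$.

Let $W=\sup_{t\ge t_0}t^q|E_t|$, which is finite. For $t\ge4\lambda t_0$, summing (5.9) over $E_t$ gives
$$t|E_t|\le C_0|E_t|+\int_0^\infty\langle1_{E_t},\mathsf T1_{E_{t'}}\rangle\,dt' .$$
Split the integral at $t/4\lambda$ and at $at$. Use the row sums on the first part, (5.10) on the second, and the column sums on the third. The result is
$$\tfrac12t|E_t|\le\big(2a\gamma(4\lambda)^q+\lambda a^{1-q}\big)Wt^{1-q}\le\tfrac14Wt^{1-q}.$$
So $t^q|E_t|\le W/2$ for $t\ge4\lambda t_0$, and hence $W\le(4\lambda t_0)^qN$. Therefore
$$\max y\le4\lambda t_0N^{1/q}\le C\varepsilon^{-n-5}.\qquad∎$$

## 6. Gluing

### 6.1 The approximate solution

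Fix a connector and work in its chart $\exp_o$. Near the $j$th foot, $\Sigma$ is a graph $\tau d_j+f_j(w)$ over $\pi_j$, with $|f_j(0)|+|df_j(0)|\le C\tau^2$. Let $\chi$ be a cutoff equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

Replace the four discs $|w|\le2\tau^{1/2}$ by a copy of $\tau\mathcal C$ whose ends are changed to the graphs of
$$\tau d_j+\chi\Big(\frac{|w|}{C\tau}\Big)f_j(w)+\Big(1-\chi\Big(\frac{|w|}{\tau^{1/2}}\Big)\Big)\,\tau g_j(w/\tau).$$
Doing this for all connectors gives a closed oriented immersed surface $\Sigma^\#$.

Let $r$ be a weight comparable to $\tau+|y|$ on the inserted parts, where $y$ is the chart coordinate. Elsewhere let it be comparable to the smaller of $1$ and the distance to the nearest foot. At scale $r$, the surface has bounded geometry.

Let $\|\xi\|_2$ be the supremum of the scale-invariant $C^{2,1/2}$ norms of $\xi$ on balls of radius $cr$. Let $\|h\|_0$ be the corresponding $C^{0,1/2}$ norm of $r^2h$.

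**Lemma 6.1.** *On $\Sigma^\#$ we have $\|H\|_0\le C\tau^{3/2}$ and $|A|\ge L^{-C}(1+\tau^2r^{-3})$.*

*Proof.* Both bounds are clear outside the inserted parts. Inside, rescale by $1/r$. The sheet $f_j$ and the metric differ from flat by $O(r)$, and the term containing $g_j$ has size $O(\tau^2/r^2)$.

Each of these two perturbations separately solves the minimal surface equation, up to $O(\tau^3)$. So $r|H|$ is bounded by a constant times their product, and $r^2|H|\le C\tau^2$. The same bound holds where $r\approx\tau$. The outer cutoff contributes $O(\tau^2/r)=O(\tau^{3/2})$.

For $r\le\tau^{3/4}$, the surface $\tau\mathcal C$ has $|A|\ge c\tau^2r^{-3}\gg1$, and the perturbation changes $A$ by $O(1)$. For $r\ge\tau^{1/2}$, the curvature of the sheet dominates.

In between, the $(2,0)$-part of $A$ is $\mathbf a+\tau^2w^{-3}\mathbf b_j$, up to an error $O(\tau^{1/4})(1+\tau^2r^{-3})$. Here $\mathbf a=\partial_w^2f_j(0)$ is within $O(\varepsilon)$ of a rotation of the model value at the site. For all $\mu\in\mathbb C\setminus0$ we have
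$$|\theta(\mathbf a)-\theta(\mathbf b_j)|\le C\,\frac{|\mathbf a+\mu\mathbf b_j|}{|\mathbf a|+|\mu\mathbf b_j|}.$$
So (4.1) prevents cancellation and gives the stated lower bound. ∎

### 6.2 The linear problem

Let $J^\#$ be the Jacobi operator of $\Sigma^\#$.

**Proposition 6.2.** *There is a linear map $h\mapsto(\xi,X)$, with $X\in\mathcal K$, such that*
$$J^\#\xi=h+\psi X^\perp,\qquad\|\xi\|_2+\sup|X|\le\tau^{-1/50}\|h\|_0 .$$

*Proof.* Identify nearby normal bundles by projection. Measured from $\|\cdot\|_2$ to $\|\cdot\|_0$, the operator $J^\#$ is within $C\tau^{1/4}$ of:

- the Jacobi operator of $\tau\mathcal C$, on $r\le2\tau^{1/4}$;
- the Jacobi operator of $\Sigma$, on $r\ge\tau^{3/4}$;
- the flat Laplacian, on the overlap, where we take $r=|w|$.

Let $\|h\|_0=1$ and put $\Lambda=L^C\varepsilon^{-n-3}$. Split $h=h_{\rm in}+h_{\rm out}$ by a cutoff at $r\approx\tau^{1/2}$.

*The inner problem.* On the compactified connector, with a local coordinate $\zeta$ vanishing at an end, the source $h_{\rm in}$ is $O(|\zeta|^{-2})$. It is supported in $|\zeta|\ge c\tau^{1/2}$. By Proposition 2.2(3), we can add point sources of size $O(L)$ at the ends to make it orthogonal to $\ker\hat J$. The Green function of $\hat J$ then gives a solution $\xi_0$ of size $L^C$ on $r\le1$, with
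$$\xi_0=\alpha_j^0+\beta_j^0\log(r/\tau)+O(L^C\tau^{1/2}/r)\qquad(4\tau^{1/2}\le r\le1).$$

*The outer problem.* On the disc of radius $3s$ about each foot, add a Green function and a bounded Jacobi field to the Dirichlet potential of $h_{\rm out}$. They can be chosen so that the sum equals
$$\alpha^0_j+\beta_j^0\log(r/\tau)+O(L^Cr/\tau^{1/2})\qquad(\tau^{3/4}\le r\le\tau^{1/2}/4).$$
Cut these fields off between radii $s$ and $2s$, and call their sum $u_0$. Away from the feet, $h_{\rm out}-Ju_0$ is bounded by $L^C$ and vanishes on every $D_p$.

By Proposition 5.4, solve
$$\mathcal Au=h_{\rm out}-Ju_0+\psi X^\perp .$$
Put $\beta_e=K_e\bar u_e/2\pi\in\mathcal F$ and
$$\xi_{\rm out}=u_0+u+\sum_p\mathsf g_p\beta_p.$$
By (4.2), $J\xi_{\rm out}=h_{\rm out}+\psi X^\perp$ away from the feet.

*Matching.* The field $u$ is Jacobi inside $D_p$, so $u(p)=\bar u(p)$. Near the feet of $e$, the field $u+\mathsf g_p\beta_p$ therefore has leading terms $\alpha_e+\beta_e\log(r/\tau)$, where
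$$\alpha_e=\bar u_e-\log(s/\tau)\beta_e+\mathsf R_e\beta_e .$$
The definition of $K_e$ says exactly that $\Pi\alpha_e=\mathsf S\beta_e$. Add the Jacobi field given by (2.3) to $\xi_0$, and call the result $\xi_{\rm in}$.

On each end, $\xi_{\rm in}$ and $\xi_{\rm out}$ now have the same leading part $\ell$, a constant plus a multiple of $\log r$. Moreover, $\xi_{\rm in}-\ell=O(\Lambda\tau^{1/4})$ at $r\approx\tau^{1/4}$, and $\xi_{\rm out}-\ell=O(\Lambda\tau^{1/4})$ at $r\approx\tau^{3/4}$. Join the two fields by
$$\xi=\ell+\big(1-\chi(r/\tau^{1/4})\big)(\xi_{\rm in}-\ell)+\chi(r/\tau^{3/4})(\xi_{\rm out}-\ell).$$

Schauder estimates and the operator comparisons give
$$\|\xi\|_2\le C\Lambda,\qquad\|J^\#\xi-h-\psi X^\perp\|_0\le C\Lambda\tau^{1/4}.$$
Since $\Lambda=o(\varepsilon^{-2n})=o(\tau^{-1/50})$, a Neumann series removes the error. ∎

## 7. Proof of Theorem 1

**Minimality.** For a normal field $\xi$ with $\|\xi\|_2\ll\tau$, transport the mean curvature of its normal graph back to $\Sigma^\#$ and project it to the normal bundle. The result is $H+J^\#\xi+\mathcal Q(\xi)$. Bounded geometry at scales $r\ge c\tau$ gives
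$$\|\mathcal Q(\xi)-\mathcal Q(\xi')\|_0\le C\tau^{-1}(\|\xi\|_2+\|\xi'\|_2)\|\xi-\xi'\|_2 .$$
By Lemma 6.1, Proposition 6.2 and the contraction principle, there are $\xi$ and $X\in\mathcal K$ with
$$H+J^\#\xi+\mathcal Q(\xi)=\psi X^\perp,\qquad\|\xi\|_2\le C\tau^{3/2-1/50}.$$

The graph $\Sigma'$ is immersed, and its mean curvature is $H'=\psi X^\perp+o(1)\sup|X|$. Since $X$ is Killing, $\int_{\Sigma'}\langle H',X\rangle=0$. By (5.2), this forces $X=0$. So $\Sigma'$ is minimal, and it is smooth by elliptic regularity.

**Curvature.** On $\Sigma^\#$ we have
$$r^2|A|\ge L^{-C}(r^2+\tau^2/r)\ge L^{-C}\tau^{4/3}.$$
Passing to the graph changes $r^2A$ by $O(\|\xi\|_2)$, and $\frac32-\frac1{50}>\frac43$. Hence $|A|\ge L^{-C}$ on $\Sigma'$.

The Gauss equation gives $K\le C\varepsilon^2-\frac12|A|^2\le-L^{-C}$. In the original metric $g$, this becomes
$$K\le-\varepsilon^{-2}L^{-C}\le-1/\varepsilon .$$

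**Area and equidistribution.** The area is $O(N)$, which gives assertion 2. The inserted parts occupy a fraction $O(L\tau)$ of the area. Elsewhere $\Sigma'$ is $C^1$-close to $\Sigma$. By (3.3), $\Sigma'$ equidistributes.

**Connectedness.** We show that one component of $\Sigma'$ carries a fraction $1-o(1)$ of the area. A union of components corresponds to a set $E\subset V$ that is closed under adjacency and under connectors. It suffices to show that every subsequential limit of $|E|/N$ is $0$ or $1$.

Fix a smooth vector field $X_0$ on $M$ with finitely many zeros, scaled to have unit size. Put $u=1_EX_0^\perp\in H^1(\Sigma)$. The second variation formula on the components in $E$ gives $|Q(u)|\le C\varepsilon^2$. As in (5.4), $B(u)\le B(X_0^\perp)=o(\varepsilon^2)$.

Write $u=X^\perp+w$ with $X\in\mathcal X_R$ and $w\in\mathcal W$. Then (5.7) gives $|X|_1+\|w\|\le C\varepsilon$. After undoing the scaling, $X$ is bounded in $H^1(M,g)$. A subsequence converges in $L^2$ to a field $X_\infty\in H^1$.

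At each point of $\Sigma$, one of $X^\perp$ and $(X-X_0)^\perp$ equals $-w$. So the mean of $|X^\perp|\,|(X-X_0)^\perp|$ tends to zero. By (3.3), $X_\infty\in\{0,X_0\}$ almost everywhere. The set $\{X_0\ne0\}$ is connected and $X_\infty\in H^1$, so $X_\infty\equiv0$ or $X_\infty\equiv X_0$. By equidistribution, $|E|/N$ tends to $0$ in the first case and to $1$ in the second.

Let $S_\varepsilon$ be the largest component of $\Sigma'$. It satisfies all three assertions. ∎

## References

- [ALRT] M. Ancona, F. Labourie, A. Roig-Sanchis, J. Toulisse, *Minimal surfaces with negative curvature in large dimensional spheres*, preprint.
- [AP] C. Arezzo, G. P. Pirola, *On the existence of periodic minimal surfaces*, J. Algebraic Geom. 8 (1999).
- [B] R. Bryant, *A duality theorem for Willmore surfaces*, J. Differential Geom. 20 (1984).
- [Ca] R. Caniato, *Negatively curved minimal surfaces in the round four-sphere*, arXiv:2610.12238.
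- [CM] D. Cioranescu, F. Murat, *Un terme étrange venu d'ailleurs*, Collège de France Seminar (1982).
- [CZ] D. R. Cheng, X. Zhou, *Existence of classical minimal surfaces in 4 and 5-manifolds*, arXiv:2606.24754.
- [DH] A. De Rosa, A. Halavati, *The anisotropic Weyl law and Grassmannian equidistribution*, arXiv:2610.18599.
- [GL] G. Gigante, P. Leopardi, *Diameter bounded equal measure partitions of Ahlfors regular metric measure spaces*, Discrete Comput. Geom. 57 (2017).
- [IMN] K. Irie, F. C. Marques, A. Neves, *Density of minimal hypersurfaces for generic metrics*, Ann. of Math. 187 (2018).
- [K] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990).
- [KM] J. Kahn, V. Markovic, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012).
- [La] H. B. Lawson, *Complete minimal surfaces in $S^3$*, Ann. of Math. 92 (1970).
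- [Lx] P. Lax, *Approximation of measure preserving transformations*, Comm. Pure Appl. Math. 24 (1971).
- [MNS] F. C. Marques, A. Neves, A. Song, *Equidistribution of minimal hypersurfaces for generic metrics*, Invent. Math. 216 (2019).
- [Mo] J.-P. Mohsen, *Construction of negatively curved complete intersections*, preprint.
- [MR] S. Montiel, A. Ros, *Schrödinger operators associated to a holomorphic map*, Lecture Notes in Math. 1481 (1991).
- [S1] A. Song, *Existence of infinitely many minimal hypersurfaces in closed manifolds*, Ann. of Math. 197 (2023).
- [S2] A. Song, *Random harmonic maps into spheres*, preprint.
- [SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).
- [T] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
- [W] B. White, *Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents*, arXiv:1901.05148.
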